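\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\LL{\mathcal{L}}\def\GG{\mathcal{G}}\def\DD{\mathcal{D}}\def\EE{\mathcal{E}}\def\SS{\mathcal{S}}
\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}\def\dv{\operatorname{div}}
\def\la{\lambda}\def\ga{\gamma}\def\vp{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Invariant measures of Dirichlet environments and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We determine the large scale fluctuations of the invariant measure of a random walk in an i.i.d.\ Dirichlet environment on $\Z^d$, $d\geq3$, with symmetric weights. For all values of the weights, its logarithm converges to a nondegenerate Gaussian free field. When the measure has more than two moments, it converges to the same field. The proof combines a quantitative homogenization estimate, valid in the presence of traps, with time reversal.
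\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq 3$ and fix weights $\alpha_1,\dots,\alpha_d>0$. Independently at each $x\in\Z^d$, choose transition probabilities $\omega(x,x\pm e_i)$ from the Dirichlet law with parameters $(\alpha_1,\alpha_1,\dots,\alpha_d,\alpha_d)$. The resulting random walk in random environment is not reversible, not balanced and not uniformly elliptic. After averaging over $\omega$ it becomes the directed edge reinforced random walk (see \cite{ST} for a survey).

By an \emph{invariant measure} we mean a positive field $\nu(x)=\nu(\tau_x\omega)$, where $\tau_x$ is the shift, such that
\[
\sum_y\nu(y)\omega(y,x)=\nu(x).
\]
If $\E\nu=1$, this is the density of the environment seen from the particle. Sabot \cite{S2} proved that such a density exists when
\[
\kappa:=4\sum_i\alpha_i-2\max_i\alpha_i>1,
\]
and that it lies in $L^p$ for every $p<\kappa$. Bouchet \cite{Bou} treated all weights by a time change. The invariant measure is unique up to a constant factor (Proposition \ref{unique}).

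These constructions proceed by compactness, and leave open how $\nu$ is correlated in space. Heuristically, a change in $\omega(x,\cdot)$ acts on $\nu$ as a dipole placed at $x$, and independent dipoles add up to a field with correlations of order $|x|^{2-d}$. Turning this into a proof requires homogenization of a nonreversible walk with no drift and no small parameter.

\subsection{Main theorem}
For a stationary field $A$ and $f\in C_c^\infty(\R^d)$ set
\[
A_L(f)=L^{-\frac{d+2}2}\sum_{x\in\Z^d}f(x/L)\,\big(A(x)-\E A\big).
\]

\begin{thm}\label{main}
Let $d\geq3$, and let $\alpha_1,\dots,\alpha_d>0$ be arbitrary. There are constants $c_1,\dots,c_d\in(0,\infty)$ such that, for every $f\in C_c^\infty(\R^d)$, the variable $(\log\nu)_L(f)$ converges in law as $L\to\infty$ to a centered Gaussian of variance
\[
\int_{\R^d} f\cdot\Big(-\sum_i c_i\partial_i^2\Big)^{-1}f .
\]
The variances converge as well. Further, $c_i\geq 1/(2\psi_1(\alpha_i))$, where $\psi_1=(\log\Gamma)''$.
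\end{thm}

By linearity the convergence holds jointly for finitely many test functions, so the scaling limit of $\log \nu$ is a Gaussian free field. The theorem includes the range $\kappa\leq1$, where traps make $\nu$ nonintegrable. When the traps are weak we can also treat the density itself.

\begin{thm}\label{density}
Suppose that $\kappa>2$, and normalize $\E\nu=1$. Then $\nu_L(f)-(\log\nu)_L(f)\to0$ in $L^2$ for every $f\in C^\infty_c(\R^d)$. In particular $\nu$ converges to the same free field.
\end{thm}

We do not treat $d=2$, weights with a drift, or $\nu$ itself when $\kappa\leq2$, and we have no closed formula for the $c_i$.

\subsection{Connections to earlier work}
To our knowledge, no scaling limit for $\nu$ was known for any symmetric weights. The limit theorems of \cite{BSS} and \cite{P} concern the position of the walk when there is a drift. For small isotropic perturbations of simple random walk there are invariance principles, proved by renormalization \cite{BK,Ba}. T\'oth \cite{T} proves a central limit theorem for divergence-free environments under an $H_{-1}$ condition, and discusses its relation to Dirichlet environments. For equations in nondivergence form without drift, which correspond to balanced walks, quantitative estimates on the invariant measure are given in \cite{AFL}.

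The closest analogue of Theorem \ref{main} is the scaling limit of the corrector in reversible, uniformly elliptic homogenization \cite{MO,MN,AKM}. That limit has spectral density $V(k)/A(k)^2$ for two quadratic forms $V$ and $A$, and need not be a free field \cite{GM}. We also arrive at a density of this shape. Time reversal then forces $V$ to be a multiple of $A$, even for unequal weights.

\subsection{Ideas of the proof}
The derivative of $(\log\nu)_L(f)$ with respect to one edge is the flux through that edge of the solution of a Poisson equation. We show that this flux is close in $L^2$ to a slowly modulated stationary field. The martingale central limit theorem then applies, as it does for the effective conductance in \cite{BSW}.

To obtain the stationary field, we estimate the variance of an approximate corrector by a spectral gap inequality. This is the method of Naddaf and Spencer, developed in \cite{GO}. In our case the energy of the corrector is not known in advance to be bounded. However, for $d\geq3$ the variance estimate gains a power of the scale, and a comparison of resolvents as in \cite{MW} bounds the energy and the variance together.

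This gain also pays for the traps. Using Sabot's flow method \cite{S1,S2}, we show that degenerate sites occur only in bounded clusters, and that they cost an arbitrarily small power of the scale. In the spirit of \cite{Bou}, we use a clock which does not run inside them.

\subsection{Summary of sections}
Section 2 constructs the invariant measure and describes where it degenerates. Section 3 contains deterministic estimates for the Poisson equation. In Section 4 we differentiate the invariant measure with respect to the environment. Section 5 constructs harmonic coordinates and expands the flux. Section 6 proves Theorems \ref{main} and \ref{density}.

\section{Time reversal and bad sites}

\subsection{Preliminaries and notation}
We write $|x|$ for the sup norm on $\Z^d$, and $B_R=\{|x|\leq R\}$. Edges $e=(e^-,e^+)$ are directed, and $e\in B$ means $e^-\in B$. Set
\[
\nabla_ev=v(e^+)-v(e^-),\qquad \dv\theta(x)=\sum_{e^-=x}\theta_e-\sum_{e^+=x}\theta_e,
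\]
and $\langle g,v\rangle=\sum_xg(x)v(x)$. A stationary field is identified with its value at $0$.

For finitely supported $g$, let $\theta^g$ be the solution of $\dv\theta=g$ of least $\ell^2$ norm, and put $\|g\|_{-1}=\|\theta^g\|_2$. The kernel of the quadratic form $\|g\|_{-1}^2$ is a multiple of the Green function of simple random walk. In particular it is $O((1+|x-y|)^{2-d})$, and $\|g\|_{-1}\leq CR\|g\|_2$ if $g$ is supported in $B_R$.

Put $\alpha_e=\alpha_i$ if $e$ is parallel to $\pm e_i$. Let $\ga_e$ be independent Gamma$(\alpha_e,1)$ variables and $\ga_x=\sum_{e^-=x}\ga_e$. Then $\omega_e=\ga_e/\ga_{e^-}$ is our environment, and it is independent of $(\ga_x)$. We work with the generator
\[
Qv(x)=\sum_{e^-=x}\ga_e\nabla_ev .
\]
Note that $\nu(x)=\pi(x)\ga_x$ is invariant for $\omega$ if and only if $\pi Q=0$.

Write $\partial_e=\ga_e\,\partial/\partial\ga_e$. A log-concave probability on $\R$ satisfies a Poincar\'e inequality \cite{Bob}, and the law of $\log\ga_e$ is log-concave. By the Efron--Stein inequality,
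\begin{equation}\label{poincare}
\Var F\leq C\sum_e\E(\partial_eF)^2
\end{equation}
for every $F\in L^2$ which has a $C^1$ version in each variable separately. This remains true if finitely many of the laws of the $\log\ga_e$ are replaced by other log-concave laws.

\subsection{A stationary solution}
On the torus $(\Z/N\Z)^d$, the time reversal of $\omega$ with respect to its stationary distribution is again a Dirichlet environment with the same weights. This is the time reversal lemma of \cite{S1} (see also \cite[Lemma 3]{ST}), specialized to symmetric weights. The next proposition follows the argument of \cite{S2}.

\begin{prop}\label{exist}
There is a positive field $\pi=e^u$, jointly stationary with $\ga$ and with joint law invariant under coordinate reflections, such that:
\begin{enumerate}
\item $\pi Q=0$;
\item the field $\check\ga_e=\ga_e\pi(e^-)/\pi(e^+)$ has the same law as $\ga$;
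\item $\E u=0$, and $\E\langle g,u\rangle^2\leq C\|g\|_{-1}^2$ for finitely supported $g$;
\item $\E e^{\langle g,u\rangle}\leq e^{C\|g\|_{-1}^2}$ if $\|\theta^g\|_\infty<\frac14\min_i\alpha_i$.
\end{enumerate}
\end{prop}

\begin{proof}
On the torus, take the solution of $\pi Q=0$ with $\sum_x u(x)=0$. We have $\sum_{e^+=x}\check\ga_e=\ga_x$, and the ratios $\check\ga_e/\ga_{e^+}$ form the reversed environment, which is a function of $\omega$. So (2) holds on the torus. For every $\theta$,
\begin{equation}\label{reversal}
\langle\dv\theta,u\rangle=\sum_e\theta_e(\log\check\ga_e-\log\ga_e).
\end{equation}
Hence $\E\langle\dv\theta,u\rangle^2\leq C\|\theta\|_2^2$. If $\|\theta\|_\infty\leq\frac14\min\alpha_i$, the Cauchy--Schwarz inequality gives
\[
\E e^{\langle\dv\theta,u\rangle}\leq\prod_e\frac{\sqrt{\Gamma(\alpha_e+2\theta_e)\Gamma(\alpha_e-2\theta_e)}}{\Gamma(\alpha_e)}\leq e^{C\|\theta\|_2^2}.
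\]
Apply this to the $\theta$ of least norm whose divergence is $g$ minus its mean. By Fourier expansion, and because $d\geq3$, this $\theta$ converges pointwise to $\theta^g$ as $N\to\infty$, and its norm converges to $\|\theta^g\|_2$. It therefore converges in $\ell^2$ and in $\ell^\infty$. Taking for $g$ small multiples of $\pm\delta_0$ shows that $u(0)$ is uniformly integrable. Any subsequential limit in law of $(\ga,u)$ has the required properties.
\end{proof}

We will see in Section 4 that $\pi$ is a function of $\ga$. Define
\[
z_e=\pi(e^-)\ga_e,\qquad \LL v(x)=\sum_{e^-=x}z_e\nabla_ev,\qquad \DD(v)=\sum_ez_e(\nabla_ev)^2 .
\]
Thus $\LL=\pi Q$ and $\dv z=0$. If $v$ is constant outside a finite set, then $\sum_x\LL v(x)=0$. If $v$ is finitely supported, then $\DD(v)=-2\langle v,\LL v\rangle$.

\subsection{Bad, regular and solid sites}
Call $x$ \emph{$t$-degenerate} if $z_e\notin[1/t,t]$ for some edge $e$ with an endpoint at $x$.

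\begin{lemma}\label{sparse}
There is $s>0$ with $\E z_e^{\pm s}<\infty$. For each $M$ there are $\ell\geq2$ and $C$ such that, for all $t\geq1$, a given cube of side $3\ell$ contains $\ell$ or more $t$-degenerate sites with probability at most $Ct^{-M}$.
\end{lemma}

\begin{proof}
Choose $s$ with $2s(\|\theta^{\delta_0}\|_\infty+1)<\frac14\min\alpha_i$, and an integer $k\geq M/s$. Since $\theta^{\delta_0}$ tends to zero at infinity, there is $R$ with the following property. If the tails of $k$ edges $e^1,\dots,e^k$ are more than $R$ apart, then Proposition \ref{exist}(4) applies to $g=2s\sum_j\pm\delta_{(e^j)^-}$, for all choices of signs. By Cauchy--Schwarz, $\E\prod_jz_{e^j}^{\pm s}\leq C$. So $k$ sites which are more than $R+2$ apart are all $t$-degenerate with probability at most $Ct^{-sk}$. Any set of $\ell=k(2R+5)^d$ sites contains $k$ such sites.
\end{proof}

We now fix a small $\eta>0$, and take $\ell$ as in the lemma with $M=\eta^{-2}$. Constants $c,C$ may depend on $d$, $\alpha$, $\eta$ and the test functions. \emph{Exponents denoted by $\delta>0$, and the constants implied in $O(\eta)$, do not depend on $\eta$.} We ask finitely many times that $\eta$ be small in terms of them.

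Let $K$ be the least positive integer such that every cube of side $3\ell$ contains fewer than $\ell$ sites $x$ which are $K(1+|x|)^\eta$-degenerate. We call these sites \emph{bad}, and put $K_R=KR^\eta$ for $R\geq1$. A union bound gives $\P(K>t)\leq Ct^{-1/\eta^2}$. Splitting according to whether $K\leq t^\eta$, we obtain for fixed $b$, small $\eta$, all $t\geq1$ and $Z\geq0$:
\begin{equation}\label{absorb}
\|Z\|_{L^2}\leq Ct^b\quad\Longrightarrow\quad \E[K^bZ]\leq t^{b\eta}\,\E Z+Ct^{-b}.
\end{equation}

Next set
\[
m(x)=\prod_{e\in x+B_{2\ell}}\big(1-(\log\ga_e)^2\big)_+^2,\qquad\rho=\pi m,
\]
and call $x$ \emph{regular} if $m(x)>0$. Observe that $|\partial_em|\leq 4\sqrt m$. The equation $\pi Q=0$ gives $\pi(e^-)\ga_e\leq\pi(e^+)\ga_{e^+}$. So if $x$ is regular, the values of $\pi$ on $x+B_{2\ell}$ are comparable. This cube contains a site which is not bad, hence
\begin{equation}\label{regular}
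(CK_R)^{-1}\leq\pi\leq CK_R\quad\text{on }x+B_{2\ell},\quad\text{for regular }x\in B_R .
\end{equation}

For $n\in\Z^d$ let $\Lambda_n=\ell n+[-\ell,2\ell-1]^d$. The \emph{core} of $\Lambda_n$ is the union of those of its sections by hyperplanes $\{x_i=\text{const}\}$ which contain no bad site. A site is \emph{solid} if it is regular or lies in some core. We write $\SS$ for the set of solid sites.

\begin{lemma}\label{solid}
\begin{enumerate}
\item A path between $\ell n+[0,\ell-1]^d$ and the complement of $\Lambda_n$ meets the core of $\Lambda_n$. The core contains more than two thirds of the sites of $\Lambda_n$.
\item Two solid sites of $B_R$ at distance at most $10\ell$ are joined by a path of length at most $C$ whose edges satisfy $z_e\geq(CK_R)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among any $\ell$ parallel sections of $\Lambda_n$, one has no bad site. This gives (1). It also shows that each core is connected, since sections in different directions meet, and that the cores of neighboring cubes share a section. A regular site is joined to a core by \eqref{regular}. This gives (2).
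\end{proof}

\section{The Poisson equation}

In this section the environment is fixed, with $K<\infty$.

\subsection{Fluxes}
For convex $\Psi$ with a subgradient $\Psi'$, we have
\begin{equation}\label{convex}
\LL\Psi(v)(x)-\Psi'(v(x))\LL v(x)=\sum_{e^-=x}z_e\big[\nabla_e\Psi(v)-\Psi'(v(x))\nabla_ev\big],
\end{equation}
and every term on the right is nonnegative. The next lemma says that a very large $z_e$ does not produce a very large flux.

\begin{lemma}\label{flux}
\begin{enumerate}
\item If $v$ is finitely supported, then $z_e|\nabla_ev|\leq\|\LL v\|_1$.
\item For any $v$ and any $e\in B_R$,
\[
z_e|\nabla_ev|\leq C\sum_{e'\in e^-+B_\ell}(z_{e'}\wedge K_R)|\nabla_{e'}v|+\sum_{y\in e^-+B_\ell}|\LL v(y)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=e^-$ and $\Psi(t)=(\pm(t-v(x)))_+$, with the sign of $\nabla_ev$, and take $\Psi'(v(x))=0$. The term of $e$ in \eqref{convex} is $z_e|\nabla_ev|$. Summing \eqref{convex} over all sites gives (1).

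For finite $U$, the identity $\dv z=0$ gives
\[
\sum_{y\in U}\LL\psi(y)=\sum_{e'\text{ leaving }U}z_{e'}\psi(e'^+)-\sum_{e'\text{ entering }U}z_{e'}\psi(e'^+).
\]
So summing \eqref{convex} over a finite set $U\ni x$ gives
\[
z_e|\nabla_ev|\leq\sum_{e'\text{ leaving }U}z_{e'}|v(e'^+)-v(x)|+\sum_{y\in U}|\LL v(y)| .
\]
Let $U$ be the set of sites reached from $x$ along edges with $z>K(1+R+\ell)^\eta$. Then $|U|<\ell$, since otherwise $x+B_\ell$ would contain $\ell$ bad sites. Edges leaving $U$ have $z\leq CK_R$. Telescoping $v(e'^+)-v(x)$ along the edges which define $U$ proves (2).
\end{proof}

We will mostly use (2) after squaring, together with $(z\wedge K_R)^2\leq K_Rz$.

\subsection{A Sobolev inequality}
By Lemma \ref{solid}(1), the components of $\Z^d\setminus\SS$ have diameter less than $3\ell$. Let $v_y\geq0$ be the function which vanishes on $\SS$ and solves $-\LL v_y=\delta_y$ off $\SS$. Then
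\[
H(y,\cdot):=\delta_y+\LL v_y
\]
is a probability vector carried by the solid sites within distance $3\ell$ of $y$. The function $Hv(y)=\sum_xH(y,x)v(x)$ agrees with $v$ on $\SS$. Let $2^*=2d/(d-2)$.

\begin{lemma}\label{sobolev}
For finitely supported $v$,
\[
\|\nabla Hv\|^2_{\ell^2(B_R)}+\|Hv\|^2_{\ell^{2^*}(B_R)}\leq CK_R\,\DD(v).
\]
\end{lemma}

\begin{proof}
The gradient bound follows from Lemma \ref{solid}(2). Let $a_j$ be the mean of $Hv$ on $B_{2^jR}$. The Poincar\'e inequality in a cube gives
\[
|a_j-a_{j+1}|^2\leq CK(2^jR)^{2-d+\eta}\DD(v).
\]
As $a_j\to0$ and $\eta<d-2$, we get $a_0^2\leq CK_RR^{2-d}\DD(v)$. Now apply the Sobolev--Poincar\'e inequality in $B_R$.
\end{proof}

\subsection{The Green function}
For a finite set $D$, let $\GG^D(\cdot,y)$ solve $-\LL v=\delta_y$ in $D$ and vanish outside $D$. Let $\GG$ be the increasing limit of $\GG^D$ as $D\uparrow\Z^d$.

\begin{lemma}\label{green}
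The function $\GG$ is finite, and the following hold.
\begin{enumerate}
\item For all $y$ and $t>0$,
\[
\#\{x\in\SS\cap B_R:\GG(x,y)>t\}\leq(CK_R/t)^{d/(d-2)} .
\]
In particular $\GG(x,y)\leq CK_R$ for $x\in\SS\cap B_R$.
\item For all $x\in\SS$ we have $\sum_{y\in B_R}\GG(x,y)\leq CK_RR^2$.
\item We have $z_e|\nabla_e\GG(\cdot,y)|\leq2$, and for $y\in B_{R/4}$,
\[
\sum_{e\notin B_R}\big(z_e\nabla_e\GG(\cdot,y)\big)^2\leq CK^2R^{-1/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use Stampacchia's truncation. Let $v=\GG^D(\cdot,y)$, and sum \eqref{convex} with $\Psi'(a)=a\wedge t$. Since $\Psi'$ is $1$-Lipschitz, each bracket is at least $\frac12(\nabla_e(v\wedge t))^2$. Thus
\begin{equation}\label{level}
\DD(v\wedge t)\leq2t .
\end{equation}
Lemma \ref{sobolev} gives (1) for $\GG^D$, and hence for $\GG$. Finiteness at one site implies finiteness everywhere, because $\GG^D(\cdot,y)$ is superharmonic in $D$ and all rates are positive.

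The adjoint of $\LL$ is the operator attached to the reversed flow, and it has the same form $\DD$. So (1) also holds with the arguments of $\GG$ exchanged. The $j$-th largest value of $\GG(x,\cdot)$ on $\SS\cap B_{R+3\ell}$ is therefore at most $CK_Rj^{-(d-2)/d}$, and these values sum to at most $CK_RR^2$. By the definition of $H$,
\begin{equation}\label{sweep}
\GG(\cdot,y)=v_y+\sum_{y'}H(y,y')\GG(\cdot,y').
\end{equation}
Since $v_y$ vanishes on $\SS$, this proves (2).

The first claim of (3) follows from Lemma \ref{flux}(1), as $\|\LL v\|_1\leq2$. For the second we may then assume $R$ large. Suppose $v(x)>t$ for some $x\notin B_{R/2}$. By the maximum principle, $x$ is joined to $y$ inside $\{v>t\}$. Such a path contains at least $cR$ solid sites of $B_R$. By (1), $t\leq t_0:=CK_RR^{-1/3}$. Thus $\GG(\cdot,y)\leq t_0$ outside $B_{R/2}$. Now \eqref{level} and Lemma \ref{flux}(2) bound the sum over $e\in B_{2R}\setminus B_R$ by $CK_R^2R^{-1/3}$. Sum over dyadic annuli.
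\end{proof}

\begin{prop}\label{poisson}
Let $r=r_0+r_1$, where $r_0,r_1$ are supported in $B_{R/4}$, and let $w=\GG r$. Then
\begin{multline*}
\sum_e(z_e\nabla_ew)^2\leq C\Big(K_R^2\|r_0\|_{-1}^2+K_R\|r_1\|_1\sup_\SS|w|\\
+\|r\|_2^2+K^2R^{-1/4}\|r\|_1^2\Big).
\end{multline*}
\end{prop}

\begin{proof}
By Lemma \ref{green}(3), the edges outside $B_R$ are accounted for by the last term. Put $r^\sharp=\sum_yr(y)H(y,\cdot)$ and $w^\sharp=\GG r^\sharp$. By \eqref{sweep}, $w=w^\sharp+\sum_yr(y)v_y$. Each $v_y$ is supported near $y$ and has fluxes at most $2$, so the second summand contributes at most $C\|r\|_2^2$.

Let $I=\langle r^\sharp,w^\sharp\rangle=\langle r,Hw\rangle$. The functions $\GG^Dr^\sharp$ converge pointwise to $w^\sharp$, and their energies converge to $2I$. So $\DD(w^\sharp)\leq2I$, and Lemma \ref{sobolev} holds for $Hw=Hw^\sharp$ with $2I$ in place of the energy. Multiplying $Hw$ by a cutoff at scale $R$, we find
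\[
|\langle r_0,Hw\rangle|\leq C\|r_0\|_{-1}(K_RI)^{1/2}.
\]
Also $|\langle r_1,Hw\rangle|\leq\|r_1\|_1\sup_\SS|w|$. Therefore
\[
I\leq CK_R\|r_0\|_{-1}^2+2\|r_1\|_1\sup_\SS|w| .
\]
Finally, Lemma \ref{flux}(2) gives $\sum_{e\in B_R}(z_e\nabla_ew^\sharp)^2\leq CK_RI+C\|r^\sharp\|_2^2$, and $\|r^\sharp\|_2\leq C\|r\|_2$.
\end{proof}

\section{Dependence on the environment}

\subsection{The killed walk}
For $0<\la\leq1$, consider the chain with generator $Q$, killed at rate $\la m(x)$. Let $G_\la$ be its Green function, the minimal nonnegative inverse of $\la m-Q$. Write $G_\la(x,y)=\GG_\la(x,y)\pi(y)$. Then $\GG_\la\uparrow\GG$ as $\la\downarrow0$.

\begin{lemma}\label{range}
The probability, averaged over $\ga$, that the walk started at $0$ leaves $B_R$ before being killed is at most $Ce^{-c\la R}$.
\end{lemma}

\begin{proof}
Run the walk without killing, and record the times at which it would be killed. When it first leaves $B_{5\ell j}$, it has used no $\ga_e$ with $e\notin B_{5\ell j}$. Let $x$ be the site $2\ell$ steps further in the direction of this jump. The cube $x+B_{2\ell}$ lies in $B_{5\ell(j+1)}\setminus B_{5\ell j}$. Say that trial $j$ succeeds if $|\log\ga_e|\leq\frac12$ throughout this cube, the walk goes straight to $x$, and it would be killed during its stay there. Given the earlier trials, this has probability at least $c\la$.
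\end{proof}

Thus the walk dies almost surely, and $\Pi_\la(x,y)=\la G_\la(x,y)m(y)$ is the law of the place where it dies. By the Borel--Cantelli lemma, the exit probabilities decay exponentially in $R$ for almost every environment.

If $p\geq0$ and $pQ\leq0$, then approximation by finite domains gives
\begin{equation}\label{excessive}
\la(pm)G_\la\leq p .
\end{equation}

\begin{lemma}\label{conserve}
We have $\la\rho G_\la=\pi$. Consequently $\la\E[\rho\cdot G_\la Z]=\E[\pi Z]$ for every stationary $Z\geq0$.
\end{lemma}

\begin{proof}
By \eqref{excessive}, $p=\pi-\la\rho G_\la$ is nonnegative. By stationarity and \eqref{regular},
\[
\E[m(0)\cdot\la(\rho G_\la)(0)]=\E\Big[\rho(0)\sum_y\Pi_\la(0,y)\Big]=\E\rho<\infty .
\]
So $p$ vanishes at regular sites. Since $p(\la m-Q)=0$, a zero of $p$ spreads to all its neighbors, and $p=0$. The second claim follows by stationarity.
\end{proof}

\subsection{Uniqueness and derivatives}

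\begin{prop}\label{unique}
The field $\pi$ is a function of $\ga$. For a constant $c>0$, the fields $p_\la=\la mG_\la$ converge to $c\pi$ in probability at every site as $\la\to0$. Every stationary positive solution of $\tilde\pi Q=0$, on any ergodic extension of the environment, is a constant multiple of $\pi$.
\end{prop}

\begin{proof}
By Lemma \ref{conserve}, $\Pi_\la$ acts on stationary fields as a Markov contraction of $L^2(\rho\P)$. If $Z$ is fixed by $\Pi_1$, or equivalently by its adjoint, then
\[
\E\Big[\rho(0)\sum_y\Pi_1(0,y)(Z(y)-Z(0))^2\Big]=0.
\]
So the fixed vectors are the fields which take the same value at all regular sites.

The operators $\la^{-1}\Pi_\la^*$ satisfy the resolvent identity. By the mean ergodic theorem for resolvents \cite[VIII.4]{Y}, $\Pi_\la^*$ converges strongly as $\la\to0$ to the projection onto the fixed vectors. Now $1/\pi\in L^2(\rho\P)$ by \eqref{regular}, and $\Pi_\la^*(1/\pi)=p_\la/\pi$. Hence $p_\la\to c\pi$ in probability at regular sites. Here $c$ is shift invariant, and it is positive, being a conditional expectation of $1/\pi$.

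Pass to a subsequence along which this convergence is almost sure. The inequality $p_\la(e^-)\ga_e\leq(1+\ga_{e^+})p_\la(e^+)$ shows that $p_\la$ stays bounded at each site. Any pointwise limit $p$ solves $pQ=0$, so \eqref{excessive} and Lemma \ref{conserve} give $p\geq(pm)G_1=c\pi$. The nonnegative solution $p-c\pi$ has a zero, hence vanishes. This proves convergence at all sites, and shows that $c\pi$ is a function of $\ga$.

By Proposition \ref{exist}(3), the averages of $u$ over large cubes tend to zero. So $\log c$ is the limit of the averages of $\log(c\pi)$. It is thus a shift invariant function of $\ga$, that is, a constant.

Finally let $\tilde\pi$ be another solution. Applying \eqref{excessive} to $\tilde\pi\wedge t\pi$ shows that $Z=(\tilde\pi/\pi)\wedge t$ satisfies $\Pi_1^*Z\leq Z$. The two sides have the same mean, so they are equal. As $t$ is arbitrary, $\tilde\pi/\pi$ is constant on regular sites, and then everywhere by the argument used for $p$.
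\end{proof}

In particular $\nu(x)=\pi(x)\ga_x$ depends only on $\omega$. Indeed, resampling all the $\ga_x$ while keeping $\omega$ multiplies $\nu$ by a constant and preserves its law.

\begin{cor}\label{derivative}
We have $\partial_eu(y)=z_e\nabla_e\GG(\cdot,y)$. Further, the variable $u^{(R)}=\E[u(0)\mid\ga_e,\,e\in B_R]$ satisfies $\E(u(0)-u^{(R)})^2\leq CR^{-1/4}$.
\end{cor}

\begin{proof}
Replace $\ga_e$ by an independent copy $\ga_e'$, and mark the new objects with primes. The resolvent identity gives
\[
p'_\la=\la m'G_\la+p_\la'\big(Q'-Q-\la(m'-m)\big)G_\la .
\]
Since $m'-m$ is finitely supported, letting $\la\to0$ yields
\[
\pi'(y)=\pi(y)+\pi'(e^-)(\ga'_e-\ga_e)\,\nabla_e\GG(\cdot,y)\,\pi(y).
\]
Solving first at $y=e^-$, we see that $\pi'(y)$ agrees almost everywhere with a fractional linear function of $\ga'_e$. This function is positive almost everywhere, so it has no zero or pole on $(0,\infty)$. Differentiating at $\ga_e'=\ga_e$ gives the formula. The second claim follows from \eqref{poincare}, applied to the variables outside $B_R$, and Lemma \ref{green}(3).
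\end{proof}

\section{Harmonic coordinates}

\subsection{The variance of the corrector}
From now on $\la$ is a power of $\frac12$. Set
\[
h_\la(x)=\sum_y\Pi_\la(x,y)\,y,\qquad\chi_\la(x)=h_\la(x)-x .
\]
The field $\chi_\la$ is stationary and $\R^d$-valued, and
\begin{equation}\label{corrector}
\LL h_\la=\la\rho\chi_\la .
\end{equation}
By Lemma \ref{range}, $\|\chi_\la\|_{L^p}\leq C_p/\la$ for all $p$. The symmetry $x\mapsto-x$ gives $\E[\rho\chi_\la]=0$.

For a field $v$ with stationary increments, put $\EE(v)=\E\sum_{e^-=0}z_e|\nabla_ev|^2$. By Lemma \ref{flux}(2) and \eqref{regular}, $z_e|\nabla_eh_\la|\leq CK(1+\max_{B_{\ell+1}}|\chi_\la|)$ when $e^-=0$. Therefore
\begin{equation}\label{apriori}
\big\|z_e^2|\nabla_eh_\la|^2\big\|_{L^2}+\big\|z_e|\nabla_eh_\la|^2\big\|_{L^2}\leq C\la^{-2}.
\end{equation}
In particular $\EE(h_\la)$ is finite, although $z_e$ need not be integrable.

\begin{prop}\label{variance}
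We have $\la\,\E[\rho|\chi_\la|^2]\leq C\la^{1/5}(1+\EE(h_\la))$.
\end{prop}

\begin{proof}
The variable $\ga_e$ affects the jump and killing rates at finitely many sites. Decomposing the path at its visits to these sites shows that $h_\la$ is $C^1$ in $\ga_e$, and the resolvent identity gives
\[
\partial_e\chi_\la(0)=\GG_\la(0,e^-)z_e\nabla_eh_\la-\la\sum_y\GG_\la(0,y)\pi(y)\,\partial_em(y)\,\chi_\la(y).
\]
Let $a$ be the mean of $\chi_\la(0)$ under the probability proportional to $m(0)\P$. This is a product measure to which \eqref{poincare} applies. Using $|\partial_em|\leq4\sqrt m$ and then stationarity, we obtain
\begin{equation}\label{WN}
\E[m|\chi_\la-a|^2]\leq C\,\E[WN],
\end{equation}
where
\[
W=\sum_{e^-=0}z_e^2|\nabla_eh_\la|^2+\la^2\pi(0)\rho(0)|\chi_\la(0)|^2,\qquad N=\sum_xm(x)\GG_\la(x,0)^2 .
\]
We have $\|W\|_{L^2}\leq C\la^{-2}$ and $\la^2\E[\rho|\chi_\la|^2]\leq C$. So Lemma \ref{flux}(2), together with \eqref{regular}, \eqref{apriori} and \eqref{absorb}, gives
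\[
\E W\leq C\la^{-O(\eta)}(1+\EE(h_\la)).
\]

We split $N=N_1+N_2$ according to whether $x$ lies in $B_R$ or not, where $R=\la^{-2}$. Lemma \ref{conserve} says that $\la\sum_x\rho(x)\GG_\la(x,0)=1$. By \eqref{regular}, the terms of $N_1$ with $\GG_\la(x,0)\leq t$ therefore sum to at most $CK_Rt/\la$. By Lemma \ref{green}(1) there are at most $(CK_R/t)^3$ other terms when $t\leq1$, each at most $CK_R^2$. Taking $t=\la^{1/4}$ gives
\[
N_1\leq CK_R^5\la^{-3/4}.
\]
For $x\notin\Lambda_0$, Lemmas \ref{solid}(1) and \ref{green}(1) bound $\GG_\la(x,0)$ by $CK$ times the probability that the walk from $x$ reaches $\Lambda_0$ alive. By Lemma \ref{range}, $\|N_2\|_{L^2}$ decays faster than any power of $\la$.

By \eqref{absorb}, the right side of \eqref{WN} is thus at most $C\la^{-3/4-O(\eta)}(1+\EE(h_\la))$. Since $\E[\rho\chi_\la]=0$, we have
\[
\E[\rho|\chi_\la|^2]\leq\E[\rho|\chi_\la-a|^2]\leq C\,\E[Km|\chi_\la-a|^2].
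\]
One more application of \eqref{absorb} finishes the proof.
\end{proof}

\begin{cor}\label{limit}
We have $\E[\rho|\chi_\la|^2]\leq C\la^{-4/5}$. There is a stationary $\R^d$-valued field $\Phi_e$ with
\[
\E\big[z_e|\Phi_e-\nabla_eh_\la|^2\big]\leq C\la^{1/5}.
\]
Further, $z_e\nabla_eh_\la$ converges in $L^2$ to $Y_e:=z_e\Phi_e$.
\end{cor}

\begin{proof}
Let $v=\chi_\la-\chi_{2\la}$. It grows at most polynomially in space, so Dynkin's formula for the walk killed at rate $m$ gives
\[
\Pi_1|v|^2-|v|^2=G_1\Big(\sum_{e^-=\,\cdot}\ga_e|\nabla_ev|^2\Big)+2G_1(v\cdot Qv).
\]
Here one stops on leaving a large cube, and passes to the limit by monotone convergence in the first term and dominated convergence in the second. Multiply by $\rho$ and take expectations. By Lemma \ref{conserve} and \eqref{corrector},
\[
\EE(v)=-2\,\E\big[\rho\,v\cdot(\la\chi_\la-2\la\chi_{2\la})\big]\leq C\la\,\E\big[\rho(|\chi_\la|^2+|\chi_{2\la}|^2)\big].
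\]
By Proposition \ref{variance}, the numbers $a_n=1+\EE(h_{2^{-n}})^{1/2}$ satisfy
\[
|a_{n+1}-a_n|\leq C2^{-n/10}(a_n+a_{n+1}).
\]
Hence they are bounded. This gives the first claim and $\EE(v)\leq C\la^{1/5}$, which gives the second. Finally, Lemma \ref{flux}(2) and \eqref{absorb} give $\E[z_e^2|\nabla_ev|^2]\leq C\la^{1/5-O(\eta)}$, which proves the third.
\end{proof}

\subsection{The homogenized matrix}
Define
\[
q(x)=\frac12\sum_{e^-=x}z_e\,\Phi_e\otimes\Phi_e,\qquad A=\E q,
\]
and define $q_\la$ in the same way using $\nabla h_\la$. By Corollary \ref{limit} and \eqref{apriori},
\begin{equation}\label{qla}
\E|q-q_\la|\leq C\la^{1/10},\qquad\|q_\la\|_{L^2}\leq C\la^{-2}.
\end{equation}
Optimizing over $\la$, we obtain for every event $\Omega$
\begin{equation}\label{ui}
\E[|q|;\Omega]\leq C\,\P(\Omega)^\delta .
\end{equation}

\begin{lemma}\label{matrix}
\begin{enumerate}
\item The matrix $A$ is positive definite.
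\item For large $R$ there is a function $q^{(R)}$ of $(\ga_e)_{e\in B_R}$ with $|q^{(R)}|\leq R$ and $\E|q(0)-q^{(R)}|\leq CR^{-\delta}$.
\item If $L^{-2}\leq\la\leq2L^{-2}$, then $\P(|\chi_\la(0)|>L^{9/10})\leq CL^{-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\xi\in\R^d$, let $M_n$ be the lower median of $\xi\cdot h_\la$ on $\Lambda_n$. By stationarity, $\E(M_{e_i}-M_0)=\ell\xi_i$. By Lemma \ref{solid}(1), $M_n$ lies between two values of $\xi\cdot h_\la$ on the core. Lemma \ref{solid}(2) and Cauchy--Schwarz now give $\xi_i^2\leq C\,\E[K]\,\EE(\xi\cdot h_\la)$. Let $\la\to0$.

(2) Take $\la$ of order $R^{-1/50}$, and let $T$ be the radial projection of matrices onto the ball of radius $\la^{-5}$. By \eqref{qla}, $\E|q-T(q_\la)|\leq C\la^{1/10}$. We make two replacements in $T(q_\la(0))$. First we replace $h_\la$ by the mean position of the walk when it dies or leaves $B_{R/2}$. By Lemma \ref{range}, and since $\pi$ has a positive moment, the $L^1$ error decays faster than any power of $R$. Then we replace the factor $\pi(0)$ by $\exp u^{(R)}$. By Corollary \ref{derivative}, this costs at most $C\la^{-5}R^{-1/8}\leq CR^{-1/40}$.

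(3) Consider the segment of length $\lceil\log^2L\rceil$ from $0$ in direction $e_1$. Outside an event of probability $CL^{-\delta}$, the following hold along it. Some site $x$ has $m(x)\geq\frac12$, by independence. Every site has $\rho|\chi_\la|^2\leq L^{17/10}$, by Corollary \ref{limit}. Every edge has $z_e\geq L^{-1/20}$ and $z_e|\nabla_eh_\la|^2\leq L^{1/20}$, by Lemma \ref{sparse} and Corollary \ref{limit}. Then $|\chi_\la(x)|\leq CL^{7/8}$, and $|\chi_\la(x)-\chi_\la(0)|\leq CL^{1/20}\log^2L$.
\end{proof}

\subsection{Expansion of the flux}

\begin{prop}\label{twoscale}
Let $\vp\in C_c^\infty(\R^d)$, $f=-\sum_{i,j}A_{ij}\partial_i\partial_j\vp$ and $g(x)=L^{-2}f(x/L)$. Then
\[
\E\sum_e\Big(z_e\nabla_e\GG g-L^{-1}\nabla\vp(e^-/L)\cdot Y_e\Big)^2=o(L^{d-2}).
\]
\end{prop}

\begin{proof}
Take $L^{-2}\leq\la\leq2L^{-2}$. We compare $\GG g$ with $\tilde v(x)=\vp(h_\la(x)/L)$, which is finitely supported almost surely. We have
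\[
w:=\GG g-\tilde v=\GG r,\qquad\text{where } r=g+\LL\tilde v .
\]
Put $\varepsilon(x)=1\wedge L^{-1}(1+\max_{|y-x|\leq1}|\chi_\la(y)|)$. Let $J(x)$ be the indicator that the support of $\vp$ contains $x/L$, or contains $h_\la(y)/L$ for some $|y-x|\leq1$. Shifting the environment by $x$ and then summing over $x$ shows that
\begin{equation}\label{count}
\sum_x\E[J(x)Z(x)]\leq CL^d\,\E Z\qquad\text{for stationary }Z\geq0 .
\end{equation}
For $x=e^-$, Taylor's formula and \eqref{corrector} give
\begin{align}
\nabla_e\tilde v&=L^{-1}\nabla\vp(x/L)\cdot\nabla_eh_\la+O\big(L^{-1}|\nabla_eh_\la|\,\varepsilon J\big),\label{taylor1}\\
\LL\tilde v(x)&=L^{-2}q_\la(x):\nabla^2\vp(x/L)+O\big(L^{-2}|q_\la|\,\varepsilon J+L^{-3}\rho|\chi_\la|J\big).\label{taylor2}
\end{align}

By Lemma \ref{matrix}(3), $\varepsilon\to0$ in probability, and $z_e\nabla_eh_\la\to Y_e$ in $L^2$. So \eqref{taylor1} and \eqref{count} prove the proposition with $\tilde v$ in place of $\GG g$. Now multiply \eqref{taylor1} by $z_e$ and sum over $e^-=x$. Since $\LL h_\la\to0$ in $L^2$, by Corollary \ref{limit} and \eqref{absorb}, we also get
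\begin{equation}\label{r2}
\E\|r\|_2^2=o(L^{d-2}).
\end{equation}

Next let $\varrho=L^{1/4}$, extend $q^{(\varrho)}$ to a stationary field, and set
\[
r_0(x)=L^{-2}\big(q^{(\varrho)}(x)-\E q^{(\varrho)}\big):\nabla^2\vp(x/L),\qquad r_1=r-r_0 .
\]
The field $q^{(\varrho)}$ is bounded by $\varrho$ and has range of dependence $2\varrho$. Therefore
\begin{equation}\label{r0}
\E\|r_0\|_{-1}^2\leq CL^{d-4}\varrho^4=CL^{d-3}.
\end{equation}
By \eqref{taylor2} and \eqref{count},
\[
\E\|r_1\|_1\leq CL^{d-2}\,\E\Big[|q-q_\la|+|q-q^{(\varrho)}|+|q|\varepsilon+L^{-1}\rho|\chi_\la|\Big].
\]
The four terms are bounded using, in order, \eqref{qla}, Lemma \ref{matrix}(2), \eqref{ui} with Lemma \ref{matrix}(3), and Corollary \ref{limit}. We obtain
\begin{equation}\label{r1}
\E\|r_1\|_1\leq CL^{d-2-\delta}.
\end{equation}

Let $\Omega$ be the event that $K\leq L^\eta$ and $|\chi_\la(x)|\leq\frac12(|x|+L^3)$ for all $x$. Its complement has probability at most $CL^{-1/\eta}$. On $\Omega$ the function $r$ is supported in $B_{3L^3}$, so $\|r\|_1^2\leq CL^{3d}\|r\|_2^2$. Also $\sup_\SS|w|\leq CK_L$ by Lemma \ref{green}(2). Apply Proposition \ref{poisson} with $R=L^{16d}$. By \eqref{r2}, \eqref{r0} and \eqref{r1},
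\[
\E\Big[\sum_e(z_e\nabla_ew)^2;\Omega\Big]\leq CL^{d-2-\delta+O(\eta)}+o(L^{d-2})=o(L^{d-2}).
\]
It remains to treat the complement of $\Omega$. Lemma \ref{green}(3) gives $\sum_e(z_e\nabla_e\GG g)^2\leq CK^2L^{3d}$, whose expectation there tends to zero. The terms involving $Y_e$ contribute $o(L^{d-2})$ there, because $Y_e\in L^2$.
\end{proof}

\section{Convergence to the free field}

\subsection{The central limit theorem}
Order the edges lexicographically by their tails, and then by direction. This order is translation invariant. Let $\mathcal F_e$ be generated by the $\ga_{e'}$ with $e'\leq e$. For $Z\in L^2$, let $T_eZ$ be the $\mathcal F_e$-measurable variable which has mean zero in $\ga_e$ and satisfies $\partial_eT_eZ=\E[Z\mid\mathcal F_e]$. By the one-dimensional Poincar\'e inequality, $T_e$ is bounded on $L^2$. If $F$ and all $\partial_eF$ lie in $L^2$, then the decomposition of $F$ into orthogonal martingale differences reads
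\begin{equation}\label{mart}
F-\E F=\sum_eT_e\partial_eF .
\end{equation}
Put $\xi_e=\log\ga_e-\E\log\ga_e$, and define matrices
\[
V=\sum_{e^-=0}\E[T_eY_e\otimes T_eY_e],\qquad M=\sum_{e^-=0}\E[\xi_e\,T_eY_e]\otimes e^+ .
\]
For $\Theta\in C_c^\infty(\R^d,\R^d)$ set
\[
\theta_e=L^{-d/2}\,\Theta(e^-/L)\cdot(e^+-e^-),\qquad S_L(\Theta)=\sum_e\theta_e\xi_e .
\]

\begin{prop}\label{clt}
Let $f\in C_c^\infty(\R^d)$, and let $\vp$ be the solution of $-\sum A_{ij}\partial_i\partial_j\vp=f$ which vanishes at infinity. Then $u_L(f)$ converges in law to a centered Gaussian of variance $\int\nabla\vp\cdot V\nabla\vp$, and its variance converges to this number. Further,
\[
\Cov(u_L(f),S_L(\Theta))\to\int\nabla\vp\cdot M\Theta .
\]
Finally, $V\neq0$.
\end{prop}

\begin{proof}
By Proposition \ref{exist}(3), $\limsup\E u_L(f)^2\leq C\int|\nabla\vp|^2$. So by approximation we may assume that $\vp$ has compact support. By Corollary \ref{derivative}, $\partial_eu_L(f)=L^{1-d/2}z_e\nabla_e\GG g$, with $g$ as in Proposition \ref{twoscale}. That proposition and \eqref{mart} give
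\[
u_L(f)=L^{-d/2}\sum_e\nabla\vp(e^-/L)\cdot T_eY_e+o(1)\quad\text{in }L^2 .
\]
The limits of the variance and covariance follow by orthogonality. The summands form a finite martingale difference array, and the $T_eY_e$ are stationary and square integrable. Hence the largest summand tends to zero in $L^2$. By the ergodic theorem, the sum of their squares converges in $L^1$ to $\int\nabla\vp\cdot V\nabla\vp$. These are the hypotheses of McLeish's central limit theorem \cite{Mc}.

Suppose that $V=0$, so that $u_L(f)\to0$ in $L^2$. Fix $e$ with $e^-=0$. Let $Z$ be a smooth compactly supported function of finitely many of the $\xi_{e'}$, including $\xi_e$. The adjoint $\partial_e^*Z$ is bounded, local and centered. So for $\vartheta\in C_c^\infty(\R^d)$, the sums $L^{-d/2}\sum_x\vartheta(x/L)(\partial_e^*Z)\circ\tau_x$ are bounded in $L^2$, and their covariance with $u_L(f)$ tends to zero. Integrating by parts and using Proposition \ref{twoscale}, we see that this covariance also tends to $\int\vartheta\,\nabla\vp\cdot\E[Y_eZ]$. Thus $\E[Y_eZ]=0$ for all $Z$ and $e$. This forces $Y=0$, contrary to Lemma \ref{matrix}(1).
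\end{proof}

\subsection{Identification of the covariance}

\begin{prop}\label{fdt}
There is $\mu>0$ such that $M=\mu\,\mathrm{Id}$ and $V=\mu A$.
\end{prop}

\begin{proof}
By \eqref{reversal} and Proposition \ref{exist}(2), $S_L(\Theta)+\langle\dv\theta,u\rangle$ has the same law as $S_L(\Theta)$. Comparing variances gives
\[
\Var\langle\dv\theta,u\rangle=-2\Cov\big(\langle\dv\theta,u\rangle,S_L(\Theta)\big).
\]
By Taylor's formula and Proposition \ref{exist}(3), $\langle\dv\theta,u\rangle=u_L(2\dv\Theta)+o(1)$ in $L^2$. Take $\Theta=\vartheta a$ with $a\in\R^d$ and $\vartheta\in C_c^\infty(\R^d)$. Write $A(k)=k\cdot Ak$ and $V(k)=k\cdot Vk$. In Fourier variables, Proposition \ref{clt} gives
\[
\int\frac{(k\cdot a)^2V(k)}{A(k)^2}|\hat\vartheta(k)|^2dk=\int\frac{(k\cdot a)(k\cdot Ma)}{A(k)}|\hat\vartheta(k)|^2dk .
\]
Both multipliers are even, bounded and continuous away from $0$. As $\vartheta$ is arbitrary, they coincide. Since $a$ is arbitrary too,
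\[
M^tk=\frac{V(k)}{A(k)}\,k\qquad\text{for all }k\neq0 .
\]
Every vector is thus an eigenvector of $M^t$. So $M=\mu\,\mathrm{Id}$ and $V=\mu A$. We have $\mu>0$ because $V$ is nonzero and positive semidefinite.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Up to a constant, $\log\nu(x)=u(x)+\log\ga_x$. The $\log\ga_x$ are i.i.d., so $(\log\nu)_L(f)-u_L(f)$ has variance $O(L^{-2})$. Propositions \ref{clt} and \ref{fdt} give convergence to the Gaussian field with spectral density $\mu/A(k)$. By reflection symmetry, $A/\mu$ is diagonal. Let $c_i$ be its entries.

Since $\Var\xi_e=\psi_1(\alpha_e)$, the choice $\Theta=\vartheta e_i$ gives $\Var S_L(\Theta)\to2\psi_1(\alpha_i)\int\vartheta^2$. By \eqref{reversal}, $\Var\langle\dv\theta,u\rangle\leq4\Var S_L(\Theta)$. Therefore $4k_i^2/\sum_jc_jk_j^2\leq8\psi_1(\alpha_i)$ for all $k\neq0$. Taking $k=e_i$ gives the lower bound on $c_i$.
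\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
By Sabot's theorem \cite{S2} and uniqueness, $\nu\in L^p$ for some $p>2$. We allow $\delta$ and $\eta$ to depend on $p$. Let $g(x)=L^{-2}f(x/L)$, $F=\langle g,\nu-u\rangle$ and $r=g(\nu-1)$. We must show that $\Var F=o(L^{d-2})$. By Corollary \ref{derivative},
\[
\partial_eF=z_e\nabla_e\GG r+g(e^-)\nu(e^-)\omega_e .
\]
The second term contributes $O(L^{d-4})$ to \eqref{poincare}. For the first, Proposition \ref{poisson} with $r_1=0$ and $R=L^{16d}$ gives
\[
\sum_e(z_e\nabla_e\GG r)^2\leq CL^{O(\eta)}K^2Z,\qquad Z=\|r\|_{-1}^2+\|r\|_2^2 .
\]
Let $\varrho=L^{1/4}$. In $\nu(0)\wedge\varrho^{1/16}$, replace $u(0)$ by $u^{(\varrho)}$. By Corollary \ref{derivative} and $\nu\in L^p$, the resulting local variable is within $CL^{-\delta}$ of $\nu(0)$ in $L^2$. Treat its centered part as in \eqref{r0}, and the remainder by $\|\cdot\|_{-1}\leq CL\|\cdot\|_2$. This gives $\E Z\leq CL^{d-2-\delta}$. We also have $\|Z\|_{L^{p/2}}\leq CL^{d-2}$. By H\"older's inequality,
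\[
\E[K^2Z]\leq L^{2\eta}\,\E Z+CL^{d-2}\big\|K^2\mathbf 1_{K>L^\eta}\big\|_{L^{p/(p-2)}}\leq CL^{d-2-\delta+2\eta}
\]
for small $\eta$. The theorem now follows from \eqref{poincare}.
\end{proof}

\end{document}
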